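# Spherical varieties have good reduction at every odd prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bao and Song constructed integral models for the affine embeddings and the canonical embedding of a symmetric space, with the expected fibres in characteristic $\neq2$. We construct such models for every embedding of every spherical homogeneous space. In particular, every wonderful variety has a smooth projective model over $\mathbb Z[1/2]$ with wonderful fibres. We also confirm Bao and Song's expectation that, over $\mathbb Z[1/2]$, their model of the canonical embedding is independent of the polarization.

## 1. Introduction

Let $G$ be a split reductive group over $\mathbb Z$, with Borel subgroup $B=TU$ and simple roots $S$. Let $X=G_{\overline{\mathbb Q}}/H$ be spherical, meaning that $B$ has an open orbit. The *Luna–Vust datum* of $X$ consists of:

- the lattice $\Lambda$ of weights of rational $B$-eigenfunctions $\chi_\lambda$;
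- the cone $\mathcal V\subset\operatorname{Hom}(\Lambda,\mathbb Q)$ of invariant valuations;
- the set $\Delta$ of colours ($B$-stable prime divisors), with the functionals $\rho_D(\lambda)=\operatorname{ord}_D\chi_\lambda$ and the simple roots moving each $D$.

Normal equivariant embeddings $X_{\mathfrak F}$ of $X$ are classified by coloured fans $\mathfrak F$. Let $P$ be the stabilizer of the open $B$-orbit and $U_P$ its unipotent radical.

**Previous results.** De Concini and Springer [DS] constructed wonderful compactifications of adjoint symmetric spaces in characteristic $\ne2$. For symmetric $X$, Bao and Song [BS1, BS2] constructed an integral model whose coordinate ring has a good filtration. They classified the affine embeddings by monoids, and built models of these and of the canonical embedding. In the group case, Li [Li] constructed models over $\mathbb Z$ of all toroidal embeddings; see also Nath [Na]. Knop and Röhrle [KR] classified connected reductive spherical subgroups in all characteristics.

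For general $X$, the only result I know of is spreading out, which discards an unspecified finite set of primes (see [Sa, §2.3]).

**New results.** Put $\mathfrak o=\mathbb Z[1/2]$.

**Theorem A.** *For every spherical homogeneous space $X$ there is a smooth $G$-scheme $\mathcal X$ over $\mathfrak o$ with $\mathcal X_{\overline{\mathbb Q}}\cong X$. For every coloured fan $\mathfrak F$ there is a flat separated $G$-scheme $\mathcal X_{\mathfrak F}\supset\mathcal X$ of finite type over $\mathfrak o$. The following hold for every algebraically closed field $k$ of characteristic $\ne2$.*

1. *$\mathcal X_k$ is a spherical homogeneous space with the same Luna–Vust datum as $X$.*
2. *$(\mathcal X_{\mathfrak F})_k$ is the embedding of $\mathcal X_k$ with fan $\mathfrak F$. Its orbit closures are the fibres of flat closed subschemes of $\mathcal X_{\mathfrak F}$.*
3. *$\mathcal X_{\mathfrak F}$ is affine, projective or proper whenever $X_{\mathfrak F}$ is. If $\mathfrak F$ has no colours, $\mathcal X_{\mathfrak F}$ is covered by the $G$-translates of an open subscheme $U_P\times Y_{\mathfrak F}$, where $Y_{\mathfrak F}$ is the toric scheme of $\mathfrak F$. In particular, wonderful varieties have smooth projective models with wonderful fibres.*
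4. *For every $B$-stable Weil divisor $\delta$, the module $H^0(\mathcal X_{\mathfrak F},\mathcal O(\delta))$ is free and commutes with base change to $k$. It is filtered by dual Weyl modules and has a basis lifting their dual canonical bases.*

**Theorem B.**

1. *Let $p$ be odd. Let $\mathcal X'$ be a smooth separated $G$-scheme over $\overline{\mathbb Z}_p$ with generic fibre $X_{\overline{\mathbb Q}_p}$. Suppose its special fibre is a homogeneous space whose invariant valuations restrict on $\Lambda$ to elements of $\mathcal V$. Then $\mathcal X'\cong\mathcal X\otimes\overline{\mathbb Z}_p$.*
2. *If $X=G/G^\theta$ is symmetric, then $\mathcal X_k\cong G_k/G_k^\theta$. For semisimple $G$, the scheme $\mathbf P_\lambda$ of [BS2, §4.4] is independent of $\lambda$ over $\mathbb Z[1/2]$.*
3. *Theorem A(3) fails at the prime $2$ for $SL_2/N(T)$.*

Corollary 10 extends the monoid classification of [BS2] to all quasi-affine $X$.

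The schemes of [BS2] are defined over $\mathbb Z$, with fibres identified away from $2$. Our affine and projective models extend to $\mathbb Z$ in the same sense, by taking closures. We do not generalize the quantization in [BS2], and we do not claim that our bases equal theirs.

**Method.** Each $p$-adic point of a wonderful variety defines a lattice in its Cox ring. We show that these lattices are parametrized by a polyhedron whose tangent cones are the valuation cones of the reductions. By a theorem of Knop, this polyhedron has no obtuse dihedral angle when $p$ is odd. This forces it to be a cone, and its apex is the desired model.

The parametrization is a $p$-adic version of spherical tropicalization [TV]. The lifting of eigenvectors follows [K1, §1] and [KR], and the extraction of $p$-th roots follows [BS2, §3.2]. The polyhedral step is Coxeter's argument for acute-angled polyhedra. The passage from wonderful to general varieties follows Brion's description of Cox rings [Br2].

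## 2. Quoted results and notation

We may replace $G$ by a central cover of the form (simply connected)$\times$(torus), since the kernel acts trivially on any flat separated model. "Eigenvector" means $B$-eigenvector. The height of a weight is its pairing with the sum of the positive coroots.

**(Q1)** ([K1], [Ti]; any characteristic.) Invariant valuations of a spherical variety are determined by their values on eigenfunctions, and form a polyhedral cone. They extend along dominant equivariant rational maps, and every closed orbit is the centre of one. Let $(C,F)$ be a coloured cone, with $C$ generated by $\rho(F)$ and $v_1,\dots,v_m\in\mathcal V$. Its simple embedding is covered by the $G$-translates of an affine chart with ring
$$\{\varphi\in\mathcal O(X\smallsetminus\textstyle\bigcup_{D\notin F}D): v_i(\varphi)\ge0\text{ for all }i\}.$$

**(Q2)** (Brion in characteristic $0$; Knop [K3, §4].) In characteristic $\ne2$, the outer normals of distinct facets of the valuation cone satisfy $(\sigma,\tau)\le0$, for a Weyl-invariant inner product.

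**(Q3)** [FK]. Let $\mathcal A\to\mathcal B$ be a surjection of commutative $G$-algebras over any base ring. Every element of $\mathcal B^U$ has a power in the image of $\mathcal A^U$. If $p\mathcal B=0$, the exponent can be taken to be a power of $p$.

**(Q4)** [Ja, II.4.13, II.14.20]. Multiplication of dual Weyl modules $\nabla(\lambda)\otimes\nabla(\mu)\to\nabla(\lambda+\mu)$ is surjective. Over a field, if a submodule $N'\subset N$ has a good filtration, then eigenvectors of $N/N'$ lift to eigenvectors of $N$.

**(Q5)** Let $\mathcal Y$ be smooth and proper over $W(\overline{\mathbb F}_p)$, with special fibre a rational variety. Then specialization identifies the Picard groups of its two fibres. Indeed, $H^1(\mathcal O)=H^2(\mathcal O)=0$ on the special fibre by [CR], so line bundles lift uniquely.

**(Q6)** ([K2], [Lu], [BL], [Br2].) Let $\bar H\subset N(H)$ be the subgroup fixing every colour. Then $X_0=G/\bar H$ has a wonderful compactification $M$, on which the centre of $G$ acts trivially. Moreover:

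- The spherical roots $\Sigma\subset\mathbb NS$ of $M$ form a basis of its weight lattice, and $\mathcal V=\{v:v(\Sigma)\le0\}$.
- Pullback identifies the colours of $M$ with $\Delta$. No nontrivial $G$-automorphism of $M$ fixes all of them.
- The colours form a basis of $\operatorname{Pic}M$ and generate its nef cone.
- Let $R=\bigoplus_{E\in\mathbb Z\Delta}H^0(M,\mathcal O(E))$. Then $R^U$ is the polynomial ring on the sections $f_D$ defining the colours and the invariant sections $s_\sigma$ defining the boundary divisors.

By [Lo, Theorems 1 and 2], every Galois conjugate of $M$ is isomorphic to $M$ by a map matching each colour with its conjugate. This map is unique by (Q6). So $M$ descends to $\mathbb Q$ with all colours defined over $\mathbb Q$. We take $R$, $f_D$ and $s_\sigma$ over $\mathbb Q$.

Let $\mathcal V_0$ be the valuation cone of $M$. Let $\omega_E$ be the weight of $f^E=\prod f_D^{E_D}$, and put $[\lambda]=\sum_D\rho_D(\lambda)D$. Then $s_\sigma$ has degree $[\sigma]$, and $\chi_\sigma=f^{[\sigma]}/s_\sigma$. A monomial $f^as^\gamma$ of degree $E$ has weight $\omega_E-\gamma$, so $R_E$ is multiplicity free.

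The big cell of the closed orbit of $M$ is $U_P$. For $a\in\mathbb N\Delta$, the *restriction* $r\mapsto(r/f^a)|_{U_P}$ maps $R_a$ onto $\nabla_{\mathbb Q}(\omega_a)\subset\mathbb Q[U_P]$. The lattices $\nabla_{\mathbb Z}(\omega_a)=\nabla_{\mathbb Q}(\omega_a)\cap\mathbb Z[U_P]$ exhaust $\mathbb Z[U_P]$.

The domain of definition of an equivariant rational map is $G$-stable. This gives the following principle.

**(E)** An equivariant birational map of integral separated $G$-schemes that identifies open sets $Y^\circ$ and $Y'^\circ$ also identifies $G\cdot Y^\circ$ and $G\cdot Y'^\circ$.

## 3. Spherical roots modulo odd primes

**Lemma 1.** *For odd $p$, the set $\Sigma$ is linearly independent in $\mathbb ZS/p\mathbb ZS$.*

*Proof.* Let $S_P$ be the set of simple roots of the Levi subgroup of $P$. It is orthogonal to $\Sigma$. Up to a factor $2$, the possible spherical roots are as follows [BL, §§1.1.6, 1.2.1].

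| support | root | forced into $S_P$ |
|---|---|---|
| $A_1\times A_1$ | $\alpha+\alpha'$ | |
| $A_n$, $B_n$ | $\alpha_1+\dots+\alpha_n$ | $\alpha_2,\dots,\alpha_{n-1}$ |
| $B_3$ | $\alpha_1+2\alpha_2+3\alpha_3$ | $\alpha_1,\alpha_2$ |
| $C_n$, $n\ge3$ | $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ | $\alpha_3,\dots,\alpha_n$ |
| $D_n$, $n\ge3$ | $2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n$ | $\alpha_2,\dots,\alpha_n$ |
| $F_4$ | $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ | $\alpha_1,\alpha_2,\alpha_3$ |
| $G_2$ | $\alpha_1+\alpha_2$ or $2\alpha_1+\alpha_2$ | (not needed) |

In the first row, $\alpha^\vee$ and $\alpha'^\vee$ agree on $\Sigma$. Halve the doubled roots, and replace each $\alpha+\alpha'$ by the two elements $\alpha,\alpha'$. The resulting elements are orthogonal to $S_P$, have connected supports, and have pairwise nonpositive inner products. It suffices to prove that they are independent modulo $p$.

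Suppose not. Take a minimal dependent subset, and let $J$ be the union of its supports. Then $J$ is connected. No vertex of $J$ can occur in exactly one element with coefficient $1$ or $2$. We use Bourbaki coordinates on $J$.

*Types $A_n$ and $B_n$.* An element containing $\alpha_1$ is $e_1-e_j$, $e_1$, $e_1+e_2-e_3-e_4$, or (only in $B_3$) $e_1+e_2+e_3$. Elements of the first two kinds have positive inner products with each other and with $\alpha_1$. The last two kinds force $\alpha_1\in S_P$ and cannot both occur. So $\alpha_1$ occurs once, with coefficient $1$, a contradiction.

*Type $F_4$.* The same argument applies to $\alpha_1$. The one additional candidate forces $\alpha_1,\alpha_2,\alpha_3\in S_P$, which excludes the others.

*Type $C_n$.* An element containing $\alpha_n$ is $2e_n$ or $e_j+e_{j+1}$. Suppose there are two, and take $j$ minimal. If $j\le n-2$, all elements are orthogonal to $e_{j+2},\dots,e_n$, which excludes the second. If $j=n-1$, the two have positive inner product. So $\alpha_n$ occurs once, with coefficient $1$.

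*Type $G_2$.* Vectors in an open half-space with nonpositive inner products are linearly independent over $\mathbb Q$, so there are at most two elements. Any two of $\alpha_1,\alpha_2,\alpha_1+\alpha_2,2\alpha_1+\alpha_2$ have determinant $\pm1$ or $\pm2$.

*Types $D_n$ ($n\geq 4$) and $E_n$.* Call the elements of row $A_n$ *paths* and those of row $D_n$ *forks*. A fork has head $\alpha_1$ and tips $\alpha_{n-1},\alpha_n$. Let $\beta$ be the branch vertex of $J$. Every leaf $\alpha$ of $J$ occurs in at least two elements.

If $\alpha\in S_P$, these elements are forks with tip $\alpha$. There can be two only if $\alpha$ is adjacent to $\beta$.

If $\alpha\notin S_P$, they are paths starting at $\alpha$, or the unique fork with head $\alpha$. That fork has positive inner product with each such path, and two nested paths also have positive inner product. So $\alpha$ occurs in exactly two elements, both paths, which diverge at $\beta$. Their interior vertices lie in $S_P$, and their ends do not.

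Some leaf is outside $S_P$. This is clear unless $J=D_4$, where no path or fork is orthogonal to all three leaves. The two paths from this leaf show that no leaf adjacent to $\beta$ is in $S_P$. Hence no leaf is in $S_P$, and every other vertex is. The elements containing leaves are therefore the three leaf-to-leaf paths. Their coefficients in the relation satisfy $c_1+c_2=c_1+c_3=c_2+c_3=0$. So $2c_1=0$, a contradiction. ∎

## 4. Lattices in the Cox ring

Let $K=\overline{\mathbb Q}_p$, with valuation $\operatorname{val}$ normalized by $\operatorname{val}p=1$. Let $O$ be its valuation ring. In §§4–6, $k=\overline{\mathbb F}_p$.

Let $\mathfrak a$ be $\mathbb Q$, $\mathfrak o$ or $O$. Call a graded $G$-stable $\mathfrak a$-subalgebra $\mathcal R\subset R\otimes\operatorname{Frac}\mathfrak a$ *good* if:

- it contains the $f_D$ and nonzero scalar multiples $s'_\sigma$ of the $s_\sigma$;
- restriction maps $\mathcal R_a$ onto $\nabla_{\mathfrak a}(\omega_a)$ for every $a\in\mathbb N\Delta$;
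- for any lifts $\tilde b\in\mathcal R_a$ of bases $\{b\}$ of these modules, the elements $s'^\gamma\tilde b$ with $\gamma\in\mathbb N\Sigma$ form a basis of $\mathcal R$.

By (Q4) and induction on height, a good $\mathcal R$ is generated by the $s'_\sigma$ and the $\mathcal R_D$. Put $d=\sum_{D\in\Delta}D$ and $\mathcal M=\operatorname{Proj}\bigoplus_n\mathcal R_{nd}$. This is a flat projective model of $M$. Let $\mathcal M^\circ=\operatorname{Spec}A$ be the chart $f^d\ne0$, so that $A=\bigcup_E\mathcal R_E/f^E$. Put $z_\sigma=s'_\sigma/f^{[\sigma]}$.

**Lemma 2.** *Let $\mathcal R$ be good.*

*(a) We have $A/(z)=\mathfrak a[U_P]$. For the roots $\beta$ of $U_P$, choose $y_\beta\in A$ of weight $-\beta$ whose images generate $\mathfrak a[U_P]$. Then $A=\mathfrak a[y,z]$ is a polynomial ring. The action gives an isomorphism $U_P\times\mathbb A^\Sigma\cong\mathcal M^\circ$, where $\mathbb A^\Sigma=\{y=0\}$.*

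*(b) The geometric fibres of $\mathcal M$ are integral. On each of them, for $w\in\mathcal V_0$, the monomial valuation*
$$w\Big(\sum h_\gamma z^\gamma\Big)=\min\{-w(\gamma):h_\gamma\neq0\},\qquad h_\gamma\text{ functions on }U_P,$$
*is $G$-invariant.*

*Proof.* (a) The first assertion follows from the basis. The $T$-weights of $A$ lie in $-\mathbb NS$, and the weight-zero part is $\mathfrak a$. By the graded Nakayama lemma, $y$ and $z$ generate $A$. They are algebraically independent because their number is $\dim M$.

The comorphism $A\to\mathfrak a[U_P]\otimes\mathfrak a[z]$ of the action is graded, is $\mathfrak a[z]$-linear, and is bijective modulo $(z)$. So it is surjective, and it is injective by dimension.

(b) On a fibre, let $r$ be a nonzero combination of basis elements of degree $E$. Each basis element satisfies
$$s'^\gamma\tilde b/f^E\in z^\gamma\,(b+(z)).$$
Among the $\gamma$ occurring in $r$ that minimize $-w(\gamma)$, take one of least height. No other $\gamma'$ contributes to the coefficient of $z^\gamma$ in $r/f^E$, so that coefficient is nonzero.

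Thus $r/f^E\neq0$. This shows that the base change of $\mathcal R$ is a domain. It also shows that $w(r/f^E)\ge c$ exactly when $r\in\sum_{-w(\gamma)\ge c}s'^\gamma\mathcal R$, and this space is $G$-stable. ∎

For $x\in X_0(K)$ and $\varphi\in K(M)$, let $v_x(\varphi)$ be the Gauss valuation of $g\mapsto\varphi(gx)$. It equals $\operatorname{val}\varphi(gx)$ for $g\in G(O)$ with general reduction. For $r\in R_E\otimes K$, put $v_x(r)=v_x(r/f^E)$. Define
$$\mathcal R(x)=\bigoplus_E\{r\in R_E\otimes K:v_x(r)\ge0\},\qquad \operatorname{trop}(x)(\sigma)=v_x(\chi_\sigma).$$

After suitably trivializing the fibres $\mathcal O(D)_x$, the module $\mathcal R(x)_E$ is the preimage of $O[G]$ under the equivariant injection $r\mapsto(g\mapsto(g^{-1}r)(x))$. So it is $G$-stable. It is free of finite rank because $x$ is defined over a finite extension of $\mathbb Q_p$. Since $v_x$ is a valuation, $\mathcal R(x)\otimes k$ is a domain. Also $\mathcal R(x)^U=O[f,s']$, where $s'_\sigma=\pi_\sigma s_\sigma$ and $\operatorname{val}\pi_\sigma=\operatorname{trop}(x)(\sigma)$.

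**Lemma 3.** *For odd $p$, every $\mathcal R(x)$ is good.*

*Proof.* Let $r\in\mathcal R(x)_E\otimes k$ be an eigenvector of weight $\mu$. By (Q3), $r^q=cf^as'^\gamma$ for some power $q$ of $p$ and some $c\neq0$. Then $\gamma=q(\omega_E-\mu)\in q\mathbb ZS$. Lemma 1 gives $\gamma\in q\mathbb N\Sigma$, and hence $a=qE-[\gamma]\in q\mathbb N\Delta$. Taking $q$-th roots in a domain shows that $r$ is a multiple of a monomial. So $(\mathcal R(x)\otimes k)^U=k[f,s']$.

Order the monomials $m_1,m_2,\dots$ of degree $E$ by nondecreasing height of their weights $\mu_i$. Let $F_i$ be the intersection of $\mathcal R(x)_E$ with the $G_K$-span of $m_1,\dots,m_i$. The lattice $F_i/F_{i-1}$ has highest weight space $Om_i$. Frobenius reciprocity gives a map $F_i/F_{i-1}\to\nabla_O(\mu_i)$ that is bijective on this weight space.

We show by induction on $i$ that this map is an isomorphism. By the inductive hypothesis and (Q4), eigenvectors of $(F_i/F_{i-1})\otimes k$ lift to $F_i\otimes k$. The eigenvectors there are multiples of $m_1,\dots,m_i$, because $\mu_j$ is not a weight of $F_i$ for $j>i$. So the kernel of the reduced map has no eigenvector and is zero. The ranks agree, so the map is an isomorphism.

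For $E=a\in\mathbb N\Delta$, the last quotient is the restriction map. If $m_i=f^as'^\gamma$, then $s'^\gamma\mathcal R(x)_a\subset F_i$, and the corresponding $s'^\gamma\tilde b$ lift a basis of $F_i/F_{i-1}$. ∎

**Lemma 4.** *Let $p$ be any prime. There are constants $c_E$ such that, for all $x,x'$ and all nonzero $r$ of degree $E$,*
$$|v_{x'}(r)-v_x(r)|\le c_E\,\|\operatorname{trop}(x')-\operatorname{trop}(x)\|.$$
*In particular, $\operatorname{trop}(x)$ determines $v_x$ and $\mathcal R(x)$.*

*Proof.* Scale $r$ so that $v_x(r)=0$. Let $W$ be the $G_O$-module it generates, and $W^n$ the span of $n$-fold products. The image of $W$ in $\mathcal R(x)\otimes k$ contains an eigenvector. Apply (Q3) to the map from $\bigoplus_nW^n$ onto the sum of the images of the $W^n$. This gives an eigenvector $m=cf^as^\gamma\in W^n$ with $v_x(m)=0$. Since $v_{x'}(m)\ge n\,v_{x'}(r)$,
$$v_{x'}(r)-v_x(r)\le\big(\operatorname{trop}(x)-\operatorname{trop}(x')\big)(\gamma/n).$$
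The weight $\omega_E-\gamma/n$ is dominant, so $\gamma/n$ lies in a bounded set depending only on $E$. Now exchange $x$ and $x'$. ∎

## 5. The apex

Let $p$ be odd, and put $\Pi=\operatorname{trop}(X_0(K))\subset\operatorname{Hom}(\mathbb Z\Sigma,\mathbb Q)$. Each $t\in\Pi$ determines a valuation $v_t$, a good algebra $\mathcal R(t)$ and a model $\mathcal M(t)$. By Lemma 2, the special fibre has an open $B$-orbit and weight lattice $\mathbb Z\Sigma$. Its valuation cone $\mathcal V(t)$ contains $\mathcal V_0$.

**Lemma 5.**

*(a) $\Pi$ is the set of rational points of a finite union of rational polyhedra.*

*(b) For $t\in\Pi$, we have $w\in\mathcal V(t)$ if and only if $t+\varepsilon w\in\Pi$ for all small rational $\varepsilon>0$.*

*(c) If $t+nw\in\Pi$ for all $n\in\mathbb N$, then $w\in\mathcal V_0$.*

*Proof.* Let $e_{D,j}$ be a basis, containing $f_D$, of the integral Weyl module generated by $f_D$. Put $\varphi_{D,j}=e_{D,j}/f_D$. These functions lie in $A$ for every good algebra. Write $g^{-1}f_D=\sum_ja_j(g)e_{D,j}$. The $a_j$ are linearly independent over every field, because $f_D$ generates the Weyl module over every field. So for $x$ in the open $B$-orbit,
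$$\operatorname{trop}(x)(\sigma)=\operatorname{val}\chi_\sigma(x)+\sum_D\rho_D(\sigma)\min_j\operatorname{val}\varphi_{D,j}(x).\tag{1}$$
The same formula computes Gauss valuations at $k((u))$-points of a special fibre, with $1/z_\sigma$ in place of $\chi_\sigma$.

(a) The map $\operatorname{trop}$ is $G(O)$-invariant, so we may restrict it to any dense open set. Choose one that is a closed subvariety of a torus whose coordinates include all $\chi_\sigma$ and $\varphi_{D,j}$. By (1), $\Pi$ is a rational piecewise linear image of its tropicalization. The Bieri–Groves theorem and the fundamental theorem of tropical geometry [MS, Ch. 3] give (a).

(b) Let $0\ne w\in\mathcal V(t)$. After scaling, $w$ is the order along the boundary divisor of a smooth two-orbit embedding. A general formal arc transversal to this divisor gives a point $\xi\in(U_P\times\mathbb G_m^\Sigma)(k((u)))$ with Gauss valuation $w$. By (1), we may truncate the coordinates of $\xi$ to Laurent polynomials.

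Lift these coordinates to $O[u^{\pm1}]$, and substitute for $u$ an element of small valuation $\varepsilon>0$. This gives $x_\varepsilon\in X_0(K)$. For fixed $\varphi\in A$ and small $\varepsilon$, we have $\operatorname{val}\varphi(x_\varepsilon)=\varepsilon\operatorname{ord}_u\varphi(\xi)$ if $\varphi(\xi)\ne0$, and $\operatorname{val}\varphi(x_\varepsilon)>0$ otherwise. For each $D$, one of the $\varphi_{D,j}$ equals $1$. So (1) gives $\operatorname{trop}(x_\varepsilon)=t+\varepsilon w$.

Conversely, suppose $t+\varepsilon w\in\Pi$ for small $\varepsilon$. For homogeneous $r\in\mathcal R(t)$, let $\tilde w(r)$ be the limit of $n\,v_{t+w/n}(r)$ along a fixed nonprincipal ultrafilter. By Lemma 4, this limit is finite if $v_t(r)=0$ and is $+\infty$ if $v_t(r)>0$. So $\tilde w$ descends to a $G(k)$-invariant valuation on homogeneous elements of $\mathcal R(t)\otimes k$, trivial on $k$. It satisfies $\tilde w(f_D)=0$ and $\tilde w(s'_\sigma)=-w(\sigma)$. As in Lemma 4, (Q3) shows that each value has the form $\tilde w(m)/n$ for an eigenvector $m$, so the values are rational. Hence $w\in\mathcal V(t)$.

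(c) In the same way, the ultrafilter limit of $v_{t+nw}/n$ is a valuation of $K(M)$ that is trivial on $K$ and restricts to $w$. It is invariant under the Zariski dense subgroup $G(O)$, and hence under $G(K)$. ∎

**Proposition 6.** *We have $\Pi=t_p+\mathcal V_0$ for a unique $t_p$. The model $\mathcal M(t_p)$ is covered by the $G$-translates of $\mathcal M^\circ$, and so is smooth.*

*Proof.* By Lemma 5(a,b), the real closure of $\Pi$ is locally convex. By the Tietze–Nakajima theorem, each connected component is convex, and hence is a polyhedron. By Lemma 5(c), its recession cone lies in the pointed cone $\mathcal V_0$. So it has a vertex.

At any vertex $t$, the outer facet normals are those of $\mathcal V(t)$. They lie in $\mathbb Q_{\ge0}\Sigma$ because $\mathcal V(t)\supset\mathcal V_0$. They have nonpositive inner products by (Q2). Hence they form a basis $\tau_1,\dots,\tau_r$.

Suppose some edge at $t$ is bounded, say the one along which $\tau_2,\dots,\tau_r$ are constant. The normals at its other end are $\tau',\tau_2,\dots,\tau_r$. The functionals $\tau'$ and $\tau_1$ have opposite signs on the direction of the edge. So $\tau'+c\tau_1=\sum_{j\ge2}a_j\tau_j$ for some $c>0$. Put
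$$\eta=\tau'+c\tau_1+\sum_{a_j<0}|a_j|\tau_j=\sum_{a_j>0}a_j\tau_j.$$
Pairing the two expressions gives $(\eta,\eta)\le0$, so $\eta=0$. But the first expression has positive height, a contradiction.

So all edges at $t$ are unbounded, and the component is $t+\mathcal V(t)$. Lemma 5(c) gives $\mathcal V(t)=\mathcal V_0$. Any two translates of $\mathcal V_0$ meet, so there is only one component.

By Lemma 2(b) and (Q1), every invariant valuation of the special fibre of $\mathcal M(t_p)$ is now monomial and nonnegative on $A\otimes k$. Thus every closed orbit meets $\mathcal M^\circ$. The same holds on the generic fibre. ∎

## 6. The wonderful model over $\mathbb Z[1/2]$

We use the following observation.

**(†)** Suppose a proper model over $O$ of a wonderful variety is covered by the translates of a chart $U_P\times\mathbb A^\Sigma$, with coordinates $z_\sigma=\pi_\sigma/\chi_\sigma$. Then $\max_xv_x(\chi_\sigma)=\operatorname{val}\pi_\sigma$, and the maximum is attained at $(1;1,\dots,1)$.

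Indeed, a general $G(O)$-translate of any $K$-point is an $O$-point of the chart.

**Lemma 7.** *Each $t_p(\sigma)$ is an integer, and $t_p=0$ for almost all $p$.*

*Proof.* The second assertion follows from (†) by spreading out $M$ and its chart.

Let $Y\subset M$ be the intersection of the boundary divisors other than that of $\sigma$. It is wonderful of rank one, with spherical root $\sigma$. Apply (†) to its closure in $\mathcal M(t_p)$. This gives $t_p(\sigma)=\max_yv_y(\chi_\sigma|_Y)$, with $y$ running over the open orbit of $Y$. Modulo $\mathbb Z$, this number depends only on the $\mathbb Q$-form of $Y$.

We first identify this form. If $\sigma\notin S$, then $2\sigma$ is not a spherical root compatible with $S_P$, because $\bar H$ is spherically closed ([Lo, Theorem 2], [BL, §2.4]). So $Y$ has no nontrivial automorphism, and its $\mathbb Q$-form is unique.

If $\sigma\in S$, the only nontrivial automorphism of $Y$ exchanges the two colours moved by $\sigma$. A colour $D$ of $M$ moved by $\sigma$ has $\langle\sigma^\vee,\omega_D\rangle=1$, so $D\cap Y$ contains exactly one of them. Thus both are defined over $\mathbb Q$, and this again determines the form.

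So we may use the split varieties in the rank-one classification ([Wa, Table 1], [BL, §1.1.6]). Parabolic induction $G\times^{Q^-}Y'$ does not change the maximum. Indeed, every $K$-point is a $G(O)$-translate of a point of $Y'$, and $v_y$ can be computed on the big cell $U_Q\times Q^-$.

In the cuspidal cases, the open orbit of $Y$ maps onto the open orbit of the variety $Z$ below. The map is an isomorphism or has flag varieties as fibres, and $\chi_\sigma$ is pulled back from $Z$.

| $\sigma$ | $Z$ |
|---|---|
| $\alpha_1+\dots+\alpha_n$ in $A_n$ | $\mathbb P^n\times(\mathbb P^n)^*$ |
| $\alpha_1+\dots+\alpha_n$ in $B_n$ | the split quadric of dimension $2n$ |
| the root of type $C_n$ | $\operatorname{Gr}(2,2n)$ |
| the root of type $F_4$ | $E_6/P_1$ |
| $\alpha_1+\alpha_2$ in $G_2$ | $\operatorname{OGr}(2,7)$ |
| all remaining cases | $\mathbb P(V)$ |

In the last row, $V$ is the natural module of $SO_n$ ($n\ge3$), the spin module of $\operatorname{Spin}_7$, or the $7$-dimensional module of $G_2$. The root $2\alpha_1+\alpha_2$ of $G_2$ was excluded above.

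Each $Z$ is a flag scheme over $\mathfrak o$ of a larger split group $G'$. Up to a rational scalar, $\chi_\sigma=h_2/h_1$, where $h_1,h_2$ are primitive integral sections of one line bundle and $h_2$ is a highest weight section for $G'$. The section $h_1$ is $G$-invariant, except in the fifth row, where it has weight $\omega_1$.

We claim that $B^-$ has a unique fixed point on $Z_k$. In the last row, this holds because $V$ is irreducible in odd characteristic. In the other rows, $G\to G'$ is the diagonal map, a folding, or $G_2\subset B_3$. Every simple root of $G'$ restricts to a simple root of $G$. So $T$ and the maximal torus of $G'$ have the same fixed points. Moreover, the sum of the negative simple root vectors of $G$ involves every negative simple root vector of $G'$ with a unit coefficient. Hence a $B^-$-fixed point is fixed by the negative Borel subgroup of $G'$, which proves the claim.

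Every $G$-orbit closure in $Z_k$ contains this point, and $h_2$ does not vanish there. So for every $y\in Z(O)$, the function $g\mapsto h_2(gy)$ has Gauss valuation $0$. That of $h_1$ is nonnegative, and is $0$ when $y$ has general reduction. Hence $\max_yv_y(h_2/h_1)=0$. ∎

Rescale the $s_\sigma$ by rational numbers so that $t_p=0$ for all odd $p$.

**Proposition 8.** *There is a good algebra $\mathbf R$ over $\mathfrak o$, with $s'_\sigma=s_\sigma$, such that $\mathbf R\otimes O=\mathcal R(t_p)$ for all odd $p$. Its model $\mathcal M$ is smooth and projective, and is covered by the translates of $U_P\times\mathbb A^\Sigma$. The colours of $M$ specialize bijectively, with multiplicity one, to the colours of each geometric fibre.*

*Proof.* We first find a single rational point that realizes every $t_p$. For a root $\beta$ of $U_P$ lying in $\mathbb Z\Sigma$, put
$$y_\beta=\frac{e_{-\beta}\chi_\beta}{\chi_\beta}=\sum_D\rho_D(\beta)\frac{e_{-\beta}f_D}{f_D},$$
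where $e_{\pm\beta}$ are Chevalley root vectors. This function is defined over $\mathbb Q$, has weight $-\beta$, and lies in $A$ for every good algebra. It satisfies $e_\beta y_\beta=\langle\beta^\vee,\beta\rangle=2$. So its restriction to $U_P$ has linear term $\pm2$ times the root coordinate. We may therefore use these $y_\beta$ in Lemma 2(a) for every odd $p$, choosing the remaining ones arbitrarily.

The fixed locus of $\bigcap_\sigma\ker\sigma\subset T$ in the chart is defined by $y_\beta=0$ for $\beta\notin\mathbb Z\Sigma$. So the generic fibre of the slice $\{y=0\}$ is defined over $\mathbb Q$ and does not depend on $p$. Let $x_0$ be its point with all $z_\sigma=1$. By (†), $\operatorname{trop}(x_0)=t_p$ for every odd $p$.

Let $\mathbf R_E$ consist of those $r\in R_E$ for which $g\mapsto(g^{-1}r)(x_0)/f^E(x_0)$ lies in $\mathfrak o[G]$. For $r=f_D$ this function has Gauss valuation $0$ at every odd $p$, since $x_0$ is an integral point of the chart. Hence $\mathbf R\otimes O=\mathcal R(x_0)=\mathcal R(t_p)$. Goodness and the covering property follow by faithful flatness.

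The colours of $\mathcal M_k$ are the components of the complement of the affine space $\mathcal M_k^\circ$. So they form a basis of $\operatorname{Pic}\mathcal M_k$, which equals $\mathbb Z\Delta$ by (Q5). Each $D\in\Delta$ specializes to a nonnegative combination of them.

Conversely, a colour of $\mathcal M_k$ contains no $G$-orbit, so its class is base-point free. Its lift is therefore nef, and is a nonnegative combination of $\Delta$ by (Q6). Two mutually inverse matrices with nonnegative integer entries are permutation matrices. ∎

## 7. Proof of Theorem A

### The homogeneous space

For $\lambda\in\Lambda$, the section $f^{[\lambda]}/\chi_\lambda$ vanishes nowhere on $X$. So $G$ acts on it by a character. Let $\mathfrak o[\Lambda]$ have basis $s^\lambda$, extending the notation $s^\gamma$. Give $s^\lambda$ degree $[\lambda]$, and let $G$ act on it by that character.

Let $\mathbb T$ be the torus with character group $\mathbb Z\Delta$. Let $\widehat{\mathcal M}=\operatorname{Spec}_{\mathcal M}\bigoplus_E\mathcal O(E)$, a $\mathbb T$-torsor over $\mathcal M$. The linearizations extend over $\mathfrak o$ because $G\times\mathcal M$ is smooth with integral fibres.

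For an uncoloured fan $\mathfrak F$ in $\mathcal V$, glue $Y_{\mathfrak F}$ from the spectra of $\mathfrak o[s^{-\lambda}:\lambda\in C^\vee\cap\Lambda]$ for $C\in\mathfrak F$. The $s_\sigma$ map both $\widehat{\mathcal M}$ and $Y_{\mathfrak F}$ to $\mathbb A^\Sigma$. Put
$$\mathcal T_{\mathfrak F}=(\widehat{\mathcal M}\times_{\mathbb A^\Sigma}Y_{\mathfrak F})/\mathbb T,\qquad\mathcal X=\mathcal T_{\{0\}}.$$
The part of $\mathcal T_{\mathfrak F}$ over $\mathcal M^\circ$ is $U_P\times Y_{\mathfrak F}$, with toric characters $\chi_\lambda=f^{[\lambda]}s^{-\lambda}$. Its translates cover $\mathcal T_{\mathfrak F}$. In particular, $\mathcal X$ is smooth. Its geometric fibres are homogeneous with weight lattice $\Lambda$, and their open $B$-orbits are the fibres of $\mathcal X^\circ=U_P\times\operatorname{Spec}\mathfrak o[\Lambda]$.

On $X$, normalize the $\chi_\lambda$ to equal $1$ at a point over $x_0$. The sections $f^{[\lambda]}/\chi_\lambda$ then define an equivariant map $X\to\mathcal X_{\overline{\mathbb Q}}$ over $X_0$. It is injective because $\bar H/H$ acts faithfully on the $\chi_\lambda$ [K2]. So it is an isomorphism.

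Now choose a regular fan with support $\mathcal V$. Then $\mathcal T_{\mathfrak F}$ is smooth and proper, with rational fibres. The Picard group of a geometric fibre is $(\mathbb Z^{\text{colours}}\oplus\mathbb Z^{\text{rays}})/\Lambda$. By (Q5), specialization is an isomorphism on the groups $\mathbb Z^{\text{colours}}$.

Distinct colours have specializations with no common component, by Proposition 8 and the flatness of $\mathcal X\to\mathcal M$. So each colour specializes to a single colour with multiplicity one, and all colours arise this way. This preserves $\rho_D$. It also preserves the simple roots moving $D$, which are those not orthogonal to $\omega_D$.

Put $\mathbf R_\Lambda=\mathbf R\otimes_{\mathfrak o[s_\sigma]}\mathfrak o[\Lambda]$. After division by $f^E$, its degree $E$ part has the basis
$$\chi_\lambda\,\tilde b/f^a,\qquad a=E+[\lambda]\in\mathbb N\Delta,\tag{2}$$
where we let $b$ run over the dual canonical basis of $\nabla(\omega_a)$. Ordering by the height of $\omega_a$ gives a filtration with factors $\nabla(\omega_E+\lambda)$.

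Let $k$ now be any algebraically closed field of characteristic $\ne2$. The argument of Lemma 2(b) shows that the elements (2) stay linearly independent on $\mathcal X_k^\circ$. Their span has a good filtration and contains every eigenvector of $H^0(\mathcal X_k,\mathcal O(E))$. By (Q4), it is the whole space. Independence modulo every odd prime then shows that (2) is also a basis of $H^0(\mathcal X,\mathcal O(E))$.

For $v\in\mathcal V$, define the monomial valuation $v(\sum h_\lambda\chi_\lambda)=\min\{v(\lambda):h_\lambda\ne0\}$ on $\mathcal X^\circ$ and its fibres. Again by the argument of Lemma 2(b), its value on a combination of the elements (2) is the least $v(\lambda)$ that occurs, and it is $G$-invariant. Conversely, an invariant valuation of $\mathcal X_k$ restricts to one of $\mathcal M_k$, so it lies in $\mathcal V$. This proves part (1).

For finitely many $v_i\in\mathcal V$ and $n_i\in\mathbb Q$, put
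$$L(E;v_i,n_i)=\{\varphi\in H^0(\mathcal X,\mathcal O(E)):v_i(\varphi)\ge-n_i\text{ for all }i\}.$$

**Lemma 9.** *The module $L(E;v_i,n_i)$ has as a basis the elements (2) with $v_i(\lambda)\ge-n_i$ for all $i$. It is filtered by dual Weyl modules, and its base change to $k$ is the analogous space on $\mathcal X_k$. The algebra $\bigoplus_{n\geq0}L(nE;v_i,nn_i)$ is finitely generated.*

*Proof.* The assertions about the module follow from the preceding paragraphs. The filtration restricts to it because the inequalities are preserved by $\lambda\mapsto\lambda-\sigma$.

By Gordan's lemma, the pairs $(n,\lambda)$ with $v_i(\lambda)\ge-nn_i$ form a finitely generated monoid. So the sum of the $s^{-\lambda}\mathbf R\,u^n$ over these pairs is a finitely generated subalgebra of $\mathbf R_\Lambda[u]$. Our algebra is its degree-zero part when $u$ is given degree $-E$. ∎

### Construction of the embeddings

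Let $(C,F)$ be a coloured cone, with $C$ generated by $\rho(F)$ and $v_i\in\mathcal V$. Put
$$E=\sum_{D\notin F}D,\qquad\Gamma=\bigoplus_nL(nE;v_i,0).$$
Let $\operatorname{Spec}A(C,F)\subset\operatorname{Proj}\Gamma$ be the chart where $1\in\Gamma_1$ does not vanish. Thus
$$A(C,F)=\{\varphi\in\mathcal O(\mathcal X^\circ):\operatorname{ord}_D\varphi\ge0\text{ for }D\in F,\ v_i(\varphi)\ge0\text{ for all }i\}.$$
This ring is spanned by elements of the form (2) with $\lambda\in C^\vee$, and it does not depend on the choice of the $v_i$.

Define $\mathcal X(C,F)=G\cdot\operatorname{Spec}A(C,F)\subset\operatorname{Proj}\Gamma$. It is flat and quasi-projective over $\mathfrak o$. By Lemma 9, (Q1) and (E), its geometric fibres are the simple embeddings with cone $(C,F)$.

If a coloured face $(C',F')$ is cut out by $\lambda\in C^\vee\cap\Lambda$, then $A(C',F')=A(C,F)[\chi_\lambda^{-1}]$. By (E), $\mathcal X(C',F')$ is open in $\mathcal X(C,F)$. The intersection of two such open sets is the union of those attached to their common faces, since this holds on geometric fibres. So the schemes $\mathcal X(C,F)$ for $(C,F)\in\mathfrak F$ glue to a scheme $\mathcal X_{\mathfrak F}$ with the required fibres. If $\mathfrak F$ has no colours, then $\mathcal X_{\mathfrak F}=\mathcal T_{\mathfrak F}$ by (E).

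An orbit closure is the centre of some integral $v\in\mathcal V$. On each chart that it meets, its ideal is $\{v\ge1\}$. By Lemma 9, the quotient by this ideal is flat and commutes with base change. This proves part (2).

The scheme $\mathcal X_{\mathfrak F}$ is normal, being flat over $\mathfrak o$ with normal fibres. Also $\mathcal X$ is dense in each fibre. So $H^0(\mathcal X_{\mathfrak F},\mathcal O(\delta))$ is a module $L(E;v_i,n_i)$, where the $v_i$ are the valuations of the boundary divisors. The same description holds on each fibre. Lemma 9 gives part (4).

### Separatedness and part (3)

For the valuative criteria it suffices to consider points $x\in\mathcal X(K')$, where $K'$ is the fraction field of a complete discrete valuation ring $O'$ over $\mathfrak o$. We may assume that $K'$ has characteristic $0$ and that the residue field is algebraically closed.

For $g\in G(O')$ with general reduction, the image of $gx$ lies in $\mathcal M^\circ(O')$. So $w(\lambda)=\operatorname{val}\chi_\lambda(gx)$ defines an element $w\in\mathcal V$. We claim that
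$$x\text{ extends to an }O'\text{-point of }\mathcal X(C,F)\iff w\in C.\tag{3}$$
If $w\in C$, every element (2) with $\lambda\in C^\vee$ is integral at $gx$, so $x$ extends. Conversely, if $x$ extends, a general translate is an $O'$-point of the chart. The ring of the chart contains $\chi_\lambda$ for all $\lambda\in C^\vee\cap\Lambda$, so $w\in C$.

Suppose $x$ extends to both $\mathcal X(C,F)$ and $\mathcal X(C',F')$. Then $w$ lies in a common coloured face. By (3), $x$ extends to the scheme of that face, and both given extensions agree with this one. So $\mathcal X_{\mathfrak F}$ is separated. If $\mathfrak F$ covers $\mathcal V$, then (3) shows that it is proper.

Finally, suppose that $X_{\mathfrak F}$ is projective with a $B$-stable ample divisor $\delta$, or affine with $\delta=0$. Put $\mathcal P=\operatorname{Proj}\bigoplus_nH^0(\mathcal X_{\mathfrak F},\mathcal O(n\delta))$. In characteristic $0$, each chart is the nonvanishing locus of an eigensection $\chi_\lambda$ of some $n\delta$ ([K1, §2], [Br1]). The corresponding open subset of $\mathcal P$ has ring $A(C,F)$. By (E) and separatedness, we get an open immersion $\mathcal X_{\mathfrak F}\to\mathcal P$.

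In the projective case, this map is proper and hence an isomorphism. In the affine case, suppose $x$ extends to an $O'$-point of $\mathcal P$. Then $w$ is nonnegative on the weight monoid. So $w$ has a centre on $X_{\mathfrak F}$ and lies in a cone of $\mathfrak F$. By (3), the map is again proper. This completes the proof of Theorem A. ∎

Put $\Lambda^+=\{\lambda\in\Lambda:[\lambda]\in\mathbb N\Delta\}$. For $\lambda\in\Lambda^+$, put $k[\mathcal X_k]_{\le\lambda}=s^{-\lambda}\mathbf R_{[\lambda]}\otimes k$.

**Corollary 10.** *Let $X$ be quasi-affine. Consider the finitely generated saturated monoids $\mathcal L\subset\Lambda^+$ that generate $\Lambda$ and satisfy $(\mathcal L-\mathbb Q_{\ge0}\Sigma)\cap\Lambda^+=\mathcal L$. The map*
$$\mathcal L\mapsto\operatorname{Spec}\sum_{\lambda\in\mathcal L}k[\mathcal X_k]_{\le\lambda}$$
*is a bijection from these monoids to the isomorphism classes of affine embeddings of $\mathcal X_k$.*

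*Proof.* Dualizing the cone $\mathbb Q_{\ge0}\mathcal L-\mathbb Q_{\ge0}\Sigma$ shows that these monoids are exactly the sets $\{\lambda\in\Lambda^+:v_i(\lambda)\ge0\}$, for finitely many $v_i\in\mathcal V$, that generate $\Lambda$. The displayed ring is then $L(0;v_i,0)\otimes k$, which is finitely generated and normal.

Since $X$ is quasi-affine, no $\rho_D$ is zero. So inverting $\chi_\lambda$, for $\lambda$ interior to $\mathcal L$, gives $k[\mathcal X^\circ_k]$. The spectrum is therefore an embedding.

Conversely, by normality the ring of an affine embedding is $L(0;v_i,0)\otimes k$, where the $v_i$ are its boundary valuations. Its weight monoid generates $\Lambda$ and recovers $\mathcal L$. ∎

## 8. Proof of Theorem B

**(1)** Choose $x'\in\mathcal X'(O)$, and let $t\in\Pi$ be the tropicalization of its image in $X_0$. The orbit map $G_O\to\mathcal X'$ is faithfully flat, by the fibrewise criterion. So the function field of $\mathcal M(t)_k$ embeds equivariantly in that of $\mathcal X'_k$. By (Q1) and the hypothesis, $\mathcal V(t)\subset\mathcal V_0$. By Lemma 5(b) and Proposition 6, $t=t_p=0$.

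Hence a general integral translate of $x'$ has the form $(u,c)$, where $u\in U_P(O)$ and $c\in\operatorname{Hom}(\Lambda,K^\times)$ takes unit values on $\Sigma$. Since $O^\times$ is divisible, we can write $c=c_0c_1$ with $c_0\in\operatorname{Hom}(\Lambda,O^\times)$ and $c_1\in\operatorname{Hom}(\Lambda/\mathbb Z\Sigma,K^\times)$. The element $c_1$ acts on $\mathcal X_K$ as a $G$-automorphism.

After changing the identification of generic fibres by $c_1$, we have $x'\in\mathcal X(O)$. Both $\mathcal X'$ and $\mathcal X_O$ are then the fppf quotient of $G_O$ by the schematic closure of the generic stabilizer of $x'$.

**(2)** The model of $G/G^\theta$ in [BS1] is flat, and its geometric fibres away from $2$ are the symmetric spaces. It is of finite type over $O$, by its good filtration and (Q4). The valuation cone of its fibres is independent of the characteristic by [BS2, §2.8]. So (1) identifies it with $\mathcal X$ over $\overline{\mathbb Z}_p$ for every odd $p$. This gives the first assertion.

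Let $G$ be semisimple and $\lambda$ regular dominant, and put $\bar\lambda=\lambda-\theta\lambda$. Let $v_i$ be the boundary valuations of the canonical embedding, whose coloured cone is $(\mathcal V,\varnothing)$. The degree $n$ part of the ring defining $\mathbf P_\lambda$ is a saturated submodule of the coordinate ring. Its highest weights are the elements of $\Lambda^+$ in $n\bar\lambda-\mathbb Q_{\ge0}\Sigma$. Over $O$ it is therefore $L(0;v_i,-nv_i(\bar\lambda))\otimes O$.

For $n=1$, the corresponding divisor is linearly equivalent to $[\bar\lambda]$. All coefficients of $[\bar\lambda]$ are positive, because $\bar\lambda$ is interior to $\Lambda^+$. So this class is the pullback of an ample class under the finite map to $M$. The proof of Theorem A(3) gives $\mathbf P_\lambda\otimes O=\mathcal X(\mathcal V,\varnothing)\otimes O$.

Thus the natural birational map $\mathbf P_\lambda\dashrightarrow\mathbf P_{\lambda'}$ is an isomorphism over $\overline{\mathbb Z}_p$ for every odd $p$. By faithful flatness, it is an isomorphism over $\mathbb Z[1/2]$.

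**(3)** Let $p=2$. The wonderful compactification of $SL_2/N(T)$ is the projective plane of binary forms $a\xi^2+b\xi\eta+c\eta^2$. Here $\Sigma=\{2\alpha\}$ and $\chi_{2\alpha}=a^2/(b^2-4ac)$. Suppose it had a proper model covered by the translates of a chart $U\times\mathbb A^1$.

By (†), $\operatorname{trop}(x)(2\alpha)$ is maximal at $x=(1;1)$. The residue field of $v_x$ is $k(U\times\mathbb A^1)$, whose eigenfunctions have weights in $2\mathbb Z\alpha$.

For any primitive integral form $y$, the function $g\mapsto a(gy)$ has Gauss valuation $0$, and the discriminant of $y$ is integral. So the maximum is also attained at $y=\xi\eta$. Lemma 4 gives $v_x=v_y$. But $b(gy)\equiv1\pmod2$, so the residue of $a/b$ is an eigenfunction of weight $\alpha$. This is a contradiction. ∎
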